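# Triangular and quadrilateral orbits of projective billiards, and Ivrii's conjecture for period four in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fierobe proved that the right-spherical triangle is the only smooth projective billiard, in any dimension, with an open set of triangular orbits. We prove an almost-everywhere form of this classification for $C^2$ mirrors with measurable line fields. We then treat period four in every dimension $d\ge3$. The only smooth projective billiard with an open set of nondegenerate physical quadrilateral orbits is the right-spherical tetrahedron. In a smooth convex projective billiard of positive curvature, the quadrilateral orbits have measure zero. They also have measure zero in every piecewise $C^2$ Euclidean or hyperbolic billiard. With the planar theorem of Glutsyuk and Kudryashov, this proves Ivrii's conjecture for period four in all dimensions.

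## 1. Introduction

### Definitions

A *mirror* is a hypersurface $\Gamma\subset\mathbb R^d$ with a transversal line $L(A)$ through each point $A$. The reflection at $A$ is the affine involution that fixes the tangent hyperplane pointwise and reverses $L(A)$ [T]. Normal lines give Euclidean billiards and, in the Klein model, hyperbolic billiards.

Take mirrors $\Gamma_1,\dots,\Gamma_k$, not necessarily distinct. For $A_j\in\Gamma_j$, let $T_j$ be the tangent hyperplane and $L_j=L(A_j)$. A *$k$-orbit* is a closed polygon $A_1\dots A_k$ such that $A_{j\pm1}\notin T_j$ and the reflection at $A_j$ exchanges the lines $A_jA_{j-1}$ and $A_jA_{j+1}$. It is *physical* if $A_{j-1}$ and $A_{j+1}$ lie on the same side of $T_j$ for every $j$. Periodic trajectories in a domain are physical.

A set of orbits is *null* if its pairs $(A_1,A_2)$ have measure zero. The billiard is *reflective* at an orbit if every nearby pair $(A_1,A_2)$ extends to a nearby orbit.

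The *right-spherical billiard* consists of $d+1$ hyperplanes in general position in $\mathbb{RP}^d$. The transversal lines of each hyperplane pass through the common point of the others. We call a $k$-orbit *right-spherical* if:

- $k=d+1$ and the $T_j$ are in general position;
- each $L_j$ contains the point $\bigcap_{i\ne j}T_i$;
- the second fundamental form of each $\Gamma_j$ vanishes at $A_j$.

Let $\alpha_i$ be an affine function defining $T_i$, and put $a_{ij}=\alpha_i(A_j)$. An orbit is *nondegenerate* if $\det(a_{ij})\ne0$. Physical triangles are always nondegenerate. A quadrilateral is nondegenerate when it spans a projective 3-space in which the four $T_j$ have no common point.

### Previous results

Fierobe [F1] proved that a $C^\infty$ planar projective billiard which is reflective at a 3-orbit is right-spherical. He also proved that the 3-orbits of a $C^\infty$ projective billiard are null when $d\ge3$. Planar reflective examples exist for all even periods $k\geq4$ [F2] and for all odd periods [Go]. The paper [Go] also has classification results for period five, for straight planar mirrors whose line fields are pencils. I know of no classification result for projective billiards with $d\ge3$ and $k>3$.

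Ivrii's conjecture [I] says that the periodic orbits of a Euclidean billiard are null. Period three was settled by Rychlik [R], Stojanov [S] and Wojtkowski [W] in the plane, and by Vorobets [V] in all dimensions. For surfaces of constant curvature see [BKNZ]. Period four was settled in the plane by Glutsyuk and Kudryashov [GK], and Glutsyuk [Gl] classified the complex planar case. The 2026 problem list [A] records period four as known only in dimension two.

### New results

**Theorem A.** Let $d\ge2$, and take three $C^2$ mirrors with Borel measurable line fields. Almost every 3-orbit is right-spherical. In particular, the 3-orbits are null if $d\ge3$. If the billiard is reflective at a 3-orbit, then $d=2$ and the billiard is right-spherical near the vertices.

**Theorem B.** Let $d\ge3$, and take four $C^\infty$ mirrors with $C^\infty$ line fields. Almost every physical nondegenerate 4-orbit is right-spherical. In particular, such orbits are null if $d\ge4$. If the billiard is reflective at such an orbit, then $d=3$ and the billiard is right-spherical near the vertices.

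**Theorem C.** Consider a projective billiard in a bounded convex domain of $\mathbb R^d$, $d\ge3$, with piecewise $C^\infty$ boundary and line field. If the Gauss curvature is positive almost everywhere, then the set of all 4-periodic trajectories is null.

**Theorem D.** For ordinary reflection in any four $C^2$ hypersurfaces of $\mathbb R^d$ or $\mathbb H^d$, $d\ge3$, the physical 4-orbits are null. Hence the 4-periodic trajectories are null in every domain with piecewise $C^2$ boundary.

Theorem A contains both real theorems of [F1]. It lowers their regularity and adds the planar positive-measure case. Theorem D assumes neither convexity nor nondegeneracy. We do not classify degenerate projective quadrilateral orbits in general, and we prove nothing new about period four when $d=2$.

Two examples explain the hypotheses.

*The exceptional case of Theorem B occurs.* The right-spherical simplex is the central projection of an orthant of $S^d$. A generic great half-circle crosses each coordinate hyperplane once, at times $t_j$, and folds to a closed orbit. Up to scaling of rows, $a_{ij}=|\sin(t_i-t_j)|$. For $d=3$, Ptolemy's identity gives $\det(a_{ij})=-4a_{12}a_{23}a_{34}a_{41}\neq0$. This example also shows that Theorem C needs a curvature hypothesis.

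*Nondegeneracy cannot be dropped from Theorem B.* Let $\sigma$ be the projective involution fixing a hyperplane $\Pi$ pointwise and a finite point $O\notin\Pi$. Take $\Gamma_1=\Gamma_3=\Pi$ with the lines through $O$, any mirror $\Gamma_2$ near $O$, and $\Gamma_4=\sigma\Gamma_2$. Every physical path $A_1A_2A_3$ closes up with $A_4=\sigma A_2$. This is a projective version of the symmetric examples in [Gl].

### Method

As in [R, S, V, W], we start from the fact that the return map has identity derivative at almost every periodic point. For quadrilaterals, this implies that the operator $G_j$ of the Jacobi equation satisfies $G_j=UG_jU$, where $U$ is the holonomy of the orbit. In the main case a trace of $G_j$ must then vanish. That condition involves only three mirrors, and differentiating it twice shows that the second fundamental forms make an arithmetic progression along the orbit. Lemma 7 uses exterior differentiation in the spirit of [BZ].

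The proof of Theorem D uses only Sections 2, 4 and 7.

## 2. The Jacobi equation

Unless stated otherwise, mirrors are $C^2$ and line fields are $C^1$.

### One vertex

Lift points to $V=\mathbb R^{d+1}$ by $A\mapsto(1,A)$, or by any positive smooth multiple of this lift. Along a mirror choose a $C^1$ covector $\alpha$ defining the tangent hyperplane. Choose a $C^1$ vector $N$ with $L=\langle A,N\rangle$ and $\alpha(N)=1$.

A variation $\delta A$ along the mirror is determined by its class $x\in\ker\alpha/\mathbb RA$. On this space define
$$S(x,y)=-\delta\alpha(y),\qquad \Lambda x=2\bigl(\delta N+\delta\alpha(N)N\bigr)\bmod A .$$
The symmetric form $S$ is the second fundamental form. At $A_j$ we denote the space by $E_j$ and these tensors by $S_j,\Lambda_j$. They depend only on $A_j$.

Fix $A_j$ and identify $E_j$ with a complement of $A_j$ in $\ker\alpha_j$. By transversality, the two neighbouring mirrors, normalized by $\alpha_j=1$, are locally $C^2$ graphs
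$$P_-(\xi)=N_j+\xi+f_-(\xi)A_j,\qquad P_+(\xi)=N_j-\xi+f_+(\xi)A_j,\qquad \xi\in E_j .$$
The reflection law says that $A_{j-1}$ and $A_{j+1}$ correspond to the same value $\xi=\xi_j$. With $u_j=f_-+f_+$, we get
$$\frac{A_{j-1}}{a_{j,j-1}}+\frac{A_{j+1}}{a_{j,j+1}}=2N_j+u_jA_j. \tag{1}$$

### Transport

Both $E_j$ and $E_{j+1}$ project isomorphically onto $V/\langle A_j,A_{j+1}\rangle$. This defines the *transport* $\tau:E_j\to E_{j+1}$.

Let $j$ run over $\mathbb Z$, and use $\tau$ to identify every $E_j$ with $E=E_0$. Let $U=\tau^{-k}\in GL(E)$. A periodic sequence of vectors now satisfies $x_{j+k}=Ux_j$. Likewise $S_{j+k}(Ux,Uy)=S_j(x,y)$ and $\Lambda_{j+k}=U\Lambda_jU^{-1}$.

Under a variation of all three vertices in (1),
$$\delta P_\pm\equiv x_{j\pm1}/a_{j,j\pm1}-\delta\alpha_j(P_\pm)P_\pm \pmod{A_j}.$$
Since $\delta\alpha_j(A_j)=0$, differentiating (1) gives the Jacobi equation
$$\frac{x_{j-1}}{a_{j,j-1}}+\frac{x_{j+1}}{a_{j,j+1}}=H_jx_j,\qquad H_jx=\Lambda_jx+u_jx-2S_j(x,\xi_j)\xi_j. \tag{2}$$

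Let $W\subset V$ be the span of the vertices. The spaces $(W\cap\ker\alpha_j)/\mathbb RA_j$ are identified with one subspace $F\subset E$ of dimension $\dim W-2$. It contains every $\xi_j$ and is $U$-invariant. Moreover, **$U$ acts trivially on $E/F\cong V/W$.**

Put $\chi=\prod_{j=1}^k a_{j,j+1}/a_{j+1,j}$. The volume form $\det(A_j,N_j,\cdot)$ on $E_j$ equals $\det(A_j,A_{j\pm1},\cdot)/a_{j,j\pm1}$. So $\tau$ has determinant $-a_{j,j+1}/a_{j+1,j}$, and
$$\det U=\det U|_F=(-1)^k/\chi. \tag{3}$$

### Balanced normalization

If $\chi=1$, we can multiply the $\alpha_j$ by constants so that, at the given orbit,
$$a_{j,j+1}=a_{j+1,j}=:l_j .$$
For physical orbits we take $l_j>0$. Define $\zeta_j\in F$ and $\varepsilon_j\in E^*$ by the following expressions at the $j$-th vertex:
$$\zeta_j=l_jA_{j-1}-l_{j-1}A_{j+1},\qquad \varepsilon_j=l_{j-1}\alpha_{j+1}-l_j\alpha_{j-1}.$$
Write $du_j$ and $d^2u_j$ for derivatives in $\xi$ with $A_j$ fixed. Then
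$$\zeta_j=2l_{j-1}l_j\,\xi_j,\qquad \varepsilon_j=l_{j-1}l_j\,du_j,\qquad \varepsilon_j(\zeta_j)=l_{j-1}l_j(a_{j-1,j+1}+a_{j+1,j-1}), \tag{4}$$
$$d^2u_j=S_{j-1}+S_{j+1}. \tag{5}$$

The formula for $du_j$ follows from $\alpha_{j\pm1}(dP_\pm)=0$. For (5), write $A_{j-1}=cP_-$, where $c=l_{j-1}$ at the orbit. Applying $\alpha_{j-1}$ to the second derivative gives $c^2S_{j-1}=c\,l_{j-1}\,d^2f_-$. The same argument applies to $f_+$.

Multiplying $\alpha_j$ by a constant multiplies $S_j$ by it and divides $N_j,\xi_j,u_j,\Lambda_j,H_j$ by it. The one-vertex identities differentiated below are homogeneous under this scaling. It is therefore harmless that the balancing constants depend on the orbit.

### Null sets

The orbits are covered by countably many neighbourhoods $M$, in each of which they are the fixed points of a $C^1$ return map. Each pair $(A_j,A_{j+1})$, and each pair $(A_j,\xi_j)$, is a $C^1$ coordinate system on $M$. For measurable $Z\subset M$, the Lebesgue density theorem and Fubini's theorem give two principles.

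**(D)** If a $C^1$ function vanishes on $Z$, its differential vanishes almost everywhere on $Z$. The same holds for the $\xi_j$-derivative of a function that is measurable in $A_j$ and $C^1$ in $\xi_j$.

**(P)** Suppose a polynomial in $\xi_j$, with coefficients measurable in $A_j$, vanishes on $Z$. Then its coefficients vanish almost everywhere on $Z$. In particular, almost everywhere, $S_j(\xi_j,\xi_j)=0$ implies $S_j=0$, and $\xi_j\wedge\Lambda_j\xi_j=0$ implies that $\Lambda_j$ is scalar.

In each case below, $Z$ is the set of orbits belonging to that case, and **we discard null subsets without further mention**. Thus $\xi_j\ne0$, so $\dim W\ge3$. By (D) the return map has identity derivative, which means that
$$\text{every solution of (2) satisfies } x_{j+k}=Ux_j. \tag{6}$$

## 3. Triangles: proof of Theorem A

First assume that the line fields are $C^1$. Here $F$ is a line.

Take a solution of (2) with $x_0=0$. Then $x_2=a_{12}H_1x_1$ and $x_{-1}=-(a_{32}/a_{31})x_1$. By (6),
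$$H_1=-\frac{a_{32}}{a_{31}a_{12}}\,U, \tag{7}$$
and similarly at the other vertices. Thus (2) restricts to $F$.

On $F\oplus F$, the step $(x_{j-1},x_j)\mapsto(x_j,x_{j+1})$ has determinant $a_{j,j+1}/a_{j,j-1}$. So (3) and (6) give $\chi=\chi^{-2}$. Hence $\chi=1$ and $U|_F=-1$.

In the balanced normalization, (7) and (4) give $H_j\xi_j=du_j(\xi_j)\,\xi_j$. Thus $\xi_j$ is an eigenvector of $\Lambda_j$. By (P), $\Lambda_j$ is a scalar $\lambda_j(A_j)$, and
$$\lambda_j+u_j-2S_j(\xi_j,\xi_j)-du_j(\xi_j)=0 .$$
Differentiate in the direction $\xi_j$ with $A_j$ fixed. By (5),
$$S_{j-1}+4S_j+S_{j+1}=0\quad\text{on }F.$$
Since $S_{j+3}=S_j$ on $F$, this is a nonsingular system of three linear equations. So $S_j(\xi_j,\xi_j)=0$, and $S_j=0$ by (P).

Now $H_1$ is scalar, so $U$ is scalar by (7). It equals $-1$ on $F$ and $1$ on $E/F$. Therefore $E=F$ and $d=2$.

The tangent lines are in general position because $\det(a_{ij})=2l_1l_2l_3\ne0$. The point $l_jA_{j-1}+l_{j-1}A_{j+1}-l_{j+1}A_j$ lies on $L_j$ by (1), and both $\alpha_{j\pm1}$ vanish on it. So the orbit is right-spherical.

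**Borel line fields.** With $A_j$ fixed, the map $A_{j-1}\mapsto A_{j+1}$ is still locally a $C^2$ diffeomorphism. By Fubini, all consecutive pairs therefore define the same null sets.

Suppose the set $Z$ of orbits that are not right-spherical is not null. Discard the orbits for which the slice of $Z$ over $A_2$ is null. Choose a point $A_1^0$ whose slice $B\subset\Gamma_2$ has positive measure. After shrinking $B$, the vertex $A_3$ of these orbits is given by a $C^2$ function of $A_2$. By (1), the line field of $\Gamma_2$ agrees on $B$ with a $C^1$ field.

The orbits of $Z$ with $A_2\in B$ still form a non-null set. Repeat this step at the other two vertices. We obtain $C^1$ line fields with a non-null set of orbits that are not right-spherical, a contradiction.

**The reflective case.** Here the same use of (1) shows that the fields are $C^1$ near the vertices. By continuity $S_j\equiv0$ there, so the mirrors are straight. Their transversal lines pass through the opposite vertices, again by continuity. ∎

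## 4. Quadrilaterals

From now on $d\ge3$, $k=4$, and orbits are physical, so $\chi>0$. Taking determinants in (6) gives $\chi^{d-1}=\chi^{-2}$. Hence $\chi=1$ and $\det U|_F=1$.

Use the balanced normalization, and put
$$b_j=a_{j,j+2},\qquad G_j=l_{j-1}l_jH_j.$$
The Jacobi equation becomes
$$l_jx_{j-1}+l_{j-1}x_{j+1}=G_jx_j. \tag{8}$$

**Lemma 1.** We have
$$G_{j+1}G_j=l_{j-1}l_{j+1}-l_jl_{j+2}U,\qquad G_j=-G_{j+2}U,\qquad G_j=UG_jU. \tag{9}$$

*Proof.* Take $x_{j-1}=0$ and $x_j=l_{j-1}v$. Then $x_{j+1}=G_jv$ and $x_{j-2}=-l_{j+2}v$. By (6), $x_{j+2}=-l_{j+2}Uv$ and $x_{j+3}=0$. Equation (8) at $j+1$ and at $j+2$ gives the first two identities. Applying the second twice, with $G_{j+4}=UG_jU^{-1}$, gives the third. ∎

Call an orbit *planar* if $\dim W=3$ and *spatial* if $\dim W=4$.

**Lemma 2.** At almost every planar orbit, each $\Lambda_j$ is a scalar $\lambda_j$, and the four vectors $O_j=2N_j-\lambda_jA_j$ are proportional.

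*Proof.* Let $i=j\pm1$. By (1) the transversal lines lie in the plane of the orbit, a fact used for triangles in [F1]. So $A_j\wedge N_j\wedge A_i\wedge N_i=0$ on $Z$. Differentiating with $A_i$ fixed gives
$$(2x\wedge N_j+A_j\wedge\Lambda_jx)\wedge A_i\wedge N_i=0\qquad(x\in E_j).$$
The vectors $A_j,A_i,N_i$ span $W$. Taking $x=\xi_j$ gives $\Lambda_j\xi_j\in F=\mathbb R\xi_j$, so $\Lambda_j$ is scalar by (P).

The identity now reads $x\wedge O_j\wedge A_i\wedge N_i=0$. Since $d\ge3$, we can take $x\notin F$, and we get $O_j\in L_i$. Thus both $O_i$ and $O_j$ represent the point $L_i\cap L_j$. ∎

**Lemma 3.** At a spatial orbit the following hold.

(a) The vectors $\zeta_j,\zeta_{j+1}$ form a basis of $F$, and
$$l_j\zeta_{j-1}+l_{j-1}\zeta_{j+1}=-b_j\zeta_j,\qquad l_j\varepsilon_{j-1}+l_{j-1}\varepsilon_{j+1}=-b_{j+2}\,\varepsilon_j. \tag{10}$$

(b) The space $\ker(U-1)$ is the isomorphic image of $\bigcap_j\ker\alpha_j$. The orbit is nondegenerate if and only if $1$ is not an eigenvalue of $U|_F$. In that case $\operatorname{im}(U-1)=F$, and $\varepsilon_j,\varepsilon_{j+1}$ restrict to a basis of $F^*$.

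(c) If $U|_F=1$, then $b_j=-b_{j+2}$. If $U|_F=-1$, then $b_j=b_{j+2}$ and $b_1b_2=l_1l_3+l_2l_4$.

(d) If $\operatorname{im}(U-1)=F$, then $G_j$ and $\Lambda_j$ preserve $F$.

*Proof.* (a) Transport to $E_2$ gives
$$\begin{aligned}
\zeta_1&=l_1A_4-b_2A_1,& \zeta_2&=l_2A_1-l_1A_3,& \zeta_3&=b_2A_3-l_2A_4,\\
\varepsilon_1&=b_4\alpha_1-l_1\alpha_4,& \varepsilon_2&=l_1\alpha_3-l_2\alpha_1,& \varepsilon_3&=l_2\alpha_4-b_4\alpha_3 .
\end{aligned} \tag{11}$$
This proves the claims for $j=2$. The other indices follow by cyclic symmetry.

(b) Represent a vector of $E$ on the $j$-th edge by the unique $y_j\in\ker\alpha_j\cap\ker\alpha_{j+1}$. Then $y_j-y_{j-1}\in\mathbb RA_j$. The four vertices are linearly independent, so $y_4=y_0$ if and only if all the $y_j$ coincide. This identifies $\ker(U-1)$.

Nondegeneracy means that $W\cap\bigcap_j\ker\alpha_j=0$, or equivalently that the $\alpha_j|_W$ form a basis of $W^*$. The remaining claims follow from $\operatorname{im}(U-1)\subset F$ and (11).

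(c) By (a), every scalar solution of the first recurrence in (10) has the form $\varphi(\zeta_j)$ with $\varphi\in F^*$. Apply the proof of Lemma 1 to this recurrence, with $-b_j$ in place of $G_j$ and $\pm1$ in place of $U$.

(d) By (9), $G_j(U-1)=(U^{-1}-1)G_j$, so $G_j$ preserves $F$. By (2), so does $\Lambda_j$. ∎

**Lemma 4.** Almost every spatial orbit with $U|_F=-1$ is right-spherical.

*Proof.* By Lemma 3 the orbit is nondegenerate and $b_j=b_{j+2}\ne0$. By (10), $\zeta_1,\zeta_3$ is a basis of $F$ and $\varepsilon_1,\varepsilon_3$ is a basis of $F^*$. Consider the point
$$O=l_2A_1+l_1A_3-b_1A_2=2l_1l_2N_2+sA_2$$
of $L_2$, where the scalar $s$ is defined by this equation. By Lemma 3(c), $O$ lies on $T_1$, $T_3$ and $T_4$. Its classes in $E_1,E_3,E_4$ are $-\zeta_2,\zeta_2,\zeta_2$ respectively.

Extend $O$ to a $C^1$ function on $M$ representing $L_2\cap T_1$, keeping the coefficient of $N_2$ constant. Apply (D) to $\alpha_i(O)=0$ for $i=1,3,4$:
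$$\alpha_1(\delta O)=-S_1(x_1,\zeta_2),\qquad \alpha_3(\delta O)=S_3(x_3,\zeta_2),\qquad \alpha_4(\delta O)=S_4(x_4,\zeta_2).$$
Modulo $\langle O,A_2\rangle$ we have $\delta O\equiv Rx_2$, where $R=l_1l_2\Lambda_2+s$. The three covectors in (11) annihilate $O$ and $A_2$. So each takes the same value on $\delta O$ as on $Rx_2$.

First take $x_2=0$, so that $l_2x_1+l_1x_3=0$. Evaluating $\varepsilon_2$ gives $(S_1-S_3)(\cdot,\zeta_2)=0$. Cyclic shifts give $(S_0-S_2)(\cdot,\zeta_1)=0$ and $(S_2-S_4)(\cdot,\zeta_3)=0$. As $S_0=S_4$ on $F$, we conclude that $S_2=S_4$ on $F$.

Next take $x_2=x\in F$. The solution with $x_1=0$ has $x_4=-x_0=(l_4/l_1)x$. The solution with $x_3=0$ has $x_4=-(l_3/l_2)x$. These two solutions give, respectively,
$$\varepsilon_1(Rx)=-l_4S_2(x,\zeta_2),\qquad \varepsilon_3(Rx)=-l_3S_2(x,\zeta_2).$$
By (11) and Lemma 3(c), $\varepsilon_1(\zeta_2)=-2l_1l_2l_4$ and $\varepsilon_3(\zeta_2)=-2l_1l_2l_3$. Since $R$ preserves $F$, it follows that
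$$Rx=\frac{S_2(x,\zeta_2)}{2l_1l_2}\,\zeta_2\qquad(x\in F).$$

Thus $\xi_2$ is an eigenvector of $\Lambda_2$, and $\Lambda_2$ is scalar by (P). Then $R|_F$ is scalar and has rank at most one, so it vanishes. Hence $S_2(\xi_2,\xi_2)=0$, and $S_2=0$ by (P). The same holds at every vertex.

All the $G_j$ are now scalar, so $U$ is scalar by the first identity in (9). This forces $E=F$, that is, $d=3$. The point $O$ and its cyclic analogues give the required incidences. ∎

**Lemma 5.** At almost every spatial orbit with $\operatorname{im}(U-1)=F$ and $U|_F$ nonscalar,
$$\operatorname{tr}(G_j|_F)=0,\qquad S_j(\zeta_j,\cdot)=\varepsilon_j,\qquad S_{j-1}+S_{j+1}=2S_j. \tag{12}$$

*Proof.* On the plane $F$, write $U=c+J$ with $c$ scalar and $J\ne0$ traceless. Since the determinant is one, $U^{-1}=c-J$. So (9) gives $G_jJ+JG_j=0$ on $F$. For $2\times2$ matrices with $J$ traceless,
$$GJ+JG=(\operatorname{tr}G)J+\operatorname{tr}(GJ)\,\mathrm{Id}.$$
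Therefore $\operatorname{tr}(G_j|_F)=0$.

We claim that $\operatorname{tr}(\Lambda_j|_F)$ depends only on $A_j$. Since $F$ is an invariant plane containing $\xi_j$, we have $\xi_j\wedge\Lambda_j\xi_j\wedge\Lambda_j^2\xi_j=0$. By (P) this holds for every vector, so the minimal polynomial of $\Lambda_j$ has degree at most two. If $\Lambda_j$ is scalar, the claim is clear. Otherwise $\xi_j$ is not an eigenvector, by (P). The characteristic polynomial of $\Lambda_j|_F$ is then the minimal polynomial of $\Lambda_j$, which proves the claim.

Call this trace $\sigma_j(A_j)$. By (2), on $Z$ we have
$$\sigma_j(A_j)+2u_j(\xi_j)-2S_j(\xi_j,\xi_j)=0.$$
Apply (D) twice with $A_j$ fixed. We get $du_j=2S_j(\xi_j,\cdot)$ and $d^2u_j=2S_j$. Now use (4) and (5). ∎

## 5. Proof of Theorem B

By Lemmas 3 and 4, it suffices to show that the set $Z$ of nondegenerate orbits with nonscalar $U|_F$ is null. The statement about reflective billiards then follows by continuity, as in Section 3.

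Suppose $Z$ has positive measure. The identities (12) hold on $Z$. Since $\varepsilon_j\neq0$, we have $S_j\ne0$, so (P) gives
$$\varepsilon_j(\zeta_j)=S_j(\zeta_j,\zeta_j)\ne0. \tag{13}$$

### Step 1. A quadric osculates all four mirrors

By (12), the form $D=(S_{j+1}-S_j)|_F$ does not depend on $j$. Substituting $\varepsilon_j=S_j(\zeta_j,\cdot)$ into (10) gives, on $F$,
$$D(l_{j-1}\zeta_{j+1}-l_j\zeta_{j-1},\,\cdot)=(b_j-b_{j+2})\,\varepsilon_j. \tag{14}$$

We show that $D=0$. Let $U_*$ denote the action of $U|_F$ on symmetric forms. Then $U_*D=D$ and $4D=(U_*-1)(S_0|_F)$. If $U|_F$ is diagonalizable over $\mathbb C$, so is $U_*$, and $D=0$.

Otherwise $U|_F$ is a Jordan block with eigenvalue $-1$. Its invariant symmetric forms are the multiples of $\varphi^2$, where $0\neq\varphi\in F^*$ and $\varphi\circ U=-\varphi$. Suppose $D\ne0$. For each $j$, equation (14) gives one of two conclusions.

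- If $b_j\ne b_{j+2}$, then $\varepsilon_j|_F$ is proportional to $\varphi$.
- If $b_j=b_{j+2}$, then (14) at $j$ and $j+2$ shows that $\varphi(\zeta_{j+1})$ and $\varphi(\zeta_{j+3})$ are positive multiples of $\varphi(\zeta_{j-1})$. But $\varphi(\zeta_{j+3})=-\varphi(\zeta_{j-1})$. Hence $\varphi(\zeta_{j\pm1})=0$.

By Lemma 3(a) and (b), neither conclusion can hold for two consecutive indices. So for some $j$, $\varepsilon_j|_F$ is proportional to $\varphi$ and $\varphi(\zeta_j)=0$. This contradicts (13).

Thus $D=0$. By (14), (13) and (4), we have $b_j=b_{j+2}\ne0$. Therefore $Q(A_i,A_j)=a_{ij}$ defines a nondegenerate symmetric form on $W$, with $Q(A_j,\cdot)=\alpha_j|_W$. It induces a form on $F$, the same at every vertex. Since $\varepsilon_j=-Q(\zeta_j,\cdot)$ on $F$ and the $\zeta_j$ span $F$, (12) gives
$$S_j=-Q\quad\text{on }F. \tag{15}$$

The nonscalar map $U|_F$ preserves $Q$ and has determinant one. Its complex eigenlines are therefore the two isotropic lines of $Q$, with distinct reciprocal eigenvalues. By $G_j=UG_jU$,
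$$G_j\text{ maps each isotropic line of }F\otimes\mathbb C\text{ into the other.} \tag{16}$$

### Step 2. The quadric is formally constant

The space $W$ and the quadric surface $\Sigma=\{Q=0\}\subset\mathbb P(W)$ extend smoothly to nearby points of $M$. To extend $Q$, balance three of the edges and symmetrize $(a_{ij})$.

Let $\mathcal D$ be the rank-four distribution on $M$ defined by $\delta A_1,\delta A_2\in W$. Consider a variation in $\mathcal D$ at a point of $Z$. All $\delta A_j$ lie in $W$ by Lemma 3(d), so $\delta W=0$. Differentiate $Q(A_j,\cdot)=\alpha_j|_W$ using (D). By (15), $\delta Q(A_j,\cdot)$ vanishes on $W\cap\ker\alpha_j$, so it equals $c_j\alpha_j|_W$ for some $c_j$. Symmetry gives $c_jl_j=c_{j+1}l_j$. Hence $\delta Q$ is proportional to $Q$, and $\delta\Sigma=0$.

Choose a density point $p\in Z$. Every smooth function vanishing on $Z$ has zero Taylor series at $p$. Let $X_1,\dots,X_4$ be a frame of $\mathcal D$, and let $\psi(s)$ be the image of $p$ under the time-one flow of $\sum s_iX_i$. In local coordinates on the manifold of quadric surfaces, each $X_i\Sigma$ has zero Taylor series at $p$. So $\Sigma\circ\psi$ has constant Taylor series.

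Pull everything back by $\psi$ and pass to Taylor series at $s=0$, allowing complex coefficients. We obtain a formal four-parameter family of closed orbits inscribed in one fixed quadric $\Sigma$. The reflection law, (8) and (16) hold for this family. Each $L_j$ is a formal function of $A_j$ alone, and any two consecutive vertices are formal coordinates on the family.

### Step 3. Reduction to one variable

Write $\Sigma(\mathbb C)=\mathbb{CP}^1\times\mathbb{CP}^1$, with points $[1:z:z':zz']$. Choose these coordinates so that the vertices $(z_j,z_j')$ are finite. Since $a_{ij}\ne0$ for $i\ne j$, the constant terms of the four $z_j$ are distinct.

Projection from $A_j$ to the affine plane $\{\alpha_j=1\}$ in $W/A_j$ sends $(z,z')$ to the point with affine coordinates $\bigl((z-z_j)^{-1},(z'-z_j')^{-1}\bigr)$. So (1) gives
$$\frac1{z_{j-1}-z_j}+\frac1{z_{j+1}-z_j}=2w_j, \tag{17}$$
where $w_j$ is a formal function of $(z_j,z_j')$.

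The isotropic lines at a vertex are the directions of the two rulings of $\Sigma$. Transport exchanges the rulings. Indeed, the plane spanned by $A_{j+1}$ and a line of $\Sigma$ through $A_j$ cuts $\Sigma$ in a second line, which passes through $A_{j+1}$ and belongs to the other ruling.

By (8) and (16), the conditions $\delta z_{j-1}=\delta z_j=0$ therefore imply $\delta z_{j+1}=0$. Differentiating (17) now shows that $w_j$ depends only on $z_j$. The next lemma gives a contradiction.

**Lemma 6.** There is no 4-periodic formal solution of (17) in which the $z_j$ have distinct constant terms, $dz_1\wedge dz_2\ne0$, and each $w_j$ is a formal function of $z_j$ alone.

We first record the structure equations of such a solution, working in the fraction field of the ring of formal series. Put $z_{ij}=z_i-z_j$ and
$$s_j=\frac1{z_{j-1,j}}-\frac1{z_{j+1,j}},\qquad \omega_j=s_j\,dz_j,\qquad h_j=\frac12+\frac{2(w_j^2-dw_j/dz_j)}{s_j^2},$$
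$$m_1=m_3=\frac{z_{14}z_{23}}{z_{13}z_{24}},\qquad m_2=m_4=\frac{z_{12}z_{34}}{z_{13}z_{24}},\qquad c=m_1-m_2,\qquad \nu=m_1m_2 .$$
Then $m_1+m_2=1$, $4\nu=1-c^2$, and $m_j^{-1}=s_js_{j+1}z_{j,j+1}^2$.

**Lemma 7.** The nonzero form $\Theta=m_j\,\omega_j\wedge\omega_{j+1}$ does not depend on $j$. Moreover,
$$\omega_{j-1}\wedge\omega_{j+1}=\frac{h_j}{\nu}\Theta,\qquad h_{j+2}=-h_j,\qquad h_1h_2=c,$$
$$d\omega_j=-2\Theta,\qquad \omega_j\wedge dh_j=(2-4h_j)\Theta,\qquad dc=-2\nu(\omega_1-\omega_2+\omega_3-\omega_4).$$

*Proof.* Differentiating (17) and dividing by $s_j$ gives
$$m_{j-1}\omega_{j-1}+m_j\omega_{j+1}=h_j\omega_j.$$
Wedging with $\omega_j$ shows that $\Theta$ is independent of $j$. Wedging with $\omega_{j-1}$ gives the first formula, and hence $h_{j+2}=-h_j$. The four forms span a two-dimensional space, and their Plücker relation gives $h_1h_2=m_1^2-m_2^2=c$.

Modulo $\omega_j$ we have $ds_j/s_j\equiv m_j\omega_{j+1}-m_{j-1}\omega_{j-1}$. Thus $\omega_j\wedge ds_j/s_j=2\Theta$, which gives $d\omega_j$. It also gives $\omega_j\wedge dh_j$, because $(2h_j-1)s_j^2$ depends only on $z_j$. Finally, $d\log(m_2/m_1)=\omega_1-\omega_2+\omega_3-\omega_4$ gives $dc$. ∎

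*Proof of Lemma 6.* The formula for $\omega_j\wedge dh_j$ shows that $h_j\ne0$. Hence $c\ne0$, and $\omega_2,\omega_4$ are independent. The form $\eta=\omega_1-\omega_3$ is closed. Lemma 7 gives
$$\omega_2\wedge\eta=-\Theta/\nu,\qquad \omega_4\wedge\eta=\Theta/\nu,\qquad \eta\wedge dc=-4h_2\Theta,$$
$$\omega_2\wedge dc=-2(c+h_1)\Theta,\qquad \omega_4\wedge dc=-2(c-h_1)\Theta.$$
It follows that
$$dh_2-\frac{2h_2}{c}\,dc=-6\nu\,\eta. \tag{18}$$
Indeed, wedging either side on the left with $\omega_2$ gives $6\Theta$, and with $\omega_4$ gives $-6\Theta$.

Divide (18) by $\nu$ and apply $d$. Since $\eta$ is closed,
$$0=\Bigl(\frac{c}{2\nu^2}+\frac2{c\nu}\Bigr)dc\wedge dh_2=\frac{dc\wedge dh_2}{2c\nu^2}.$$
But (18) also gives $dc\wedge dh_2=6\nu\,\eta\wedge dc=-24\nu h_2\Theta\ne0$. This contradiction proves Lemma 6 and Theorem B. ∎

## 6. Proof of Theorem C

Choose each $\alpha_j$ positive on the domain. At almost every orbit, the $S_j$ are positive definite and the four vertices are distinct. Each $T_j$ then meets the closed domain only at $A_j$, so $b_j>0$. We exclude each type of orbit in turn.

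**Planar orbits.** Here $U$ acts trivially on the line $F$ and on $E/F\ne0$. By (9), $G_1+G_3$ acts as zero on both. By Lemma 2 and (2), $G_j$ acts by a scalar on each, and the scalar on $E/F$ exceeds the one on $F$ by $2l_{j-1}l_jS_j(\xi_j,\xi_j)>0$. This is a contradiction.

For spatial orbits, Lemma 3(c) gives $U|_F\ne1$. So $U-1$ has rank one or two.

**Rank two.** If $U|_F=-1$, the orbit is nondegenerate. If $U|_F$ is nonscalar, Lemma 5 shows that $(S_j)_{j\in\mathbb Z}$ is an arithmetic progression of positive definite forms. It is therefore constant, and hence $U$-invariant. So $U|_F$ is a nontrivial rotation, and the orbit is again nondegenerate. In both cases Theorem B gives $S_j=0$, a contradiction.

**Rank one.** Since $\det U=1$, we can write $U=1+v\otimes\varphi$ with $\varphi(v)=0$. The identity $G_jU=U^{-1}G_j$ gives scalars $\kappa_j$ with
$$H_jv=\kappa_jv,\qquad \varphi\circ H_j=-\kappa_j\varphi .$$
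By Lemma 3(b), $\varepsilon_j$ vanishes on $\ker\varphi$. So $du_j$ is proportional to $\varphi$, and $du_j(\xi_j)>0$ by (4). Thus
$$du_j\wedge(du_j\circ H_j)=0\quad\text{on }Z.$$

Differentiate this identity in $\xi_j$ in the direction $v$, with $A_j$ fixed. Writing $\beta=d^2u_j(v,\cdot)$, we obtain
$$du_j\wedge\bigl(\kappa_j\beta+\beta\circ H_j+du_j\circ\partial_vH_j\bigr)=0.$$
The covector in parentheses therefore annihilates $v$. By (2), $(\partial_vH_j)v\equiv-2S_j(v,v)\xi_j$ modulo $v$. Using (5), we get
$$\kappa_j\,(S_{j-1}+S_{j+1})(v,v)=S_j(v,v)\,du_j(\xi_j)>0 .$$
So every $\kappa_j$ is positive. But (9) gives $G_1v=-G_3v$, a contradiction. ∎

## 7. Proof of Theorem D

In $\mathbb R^d$ put $\operatorname{sn}t=t$ and $\operatorname{ct}t=1/t$. In $\mathbb H^d$ put $\operatorname{sn}=\sinh$ and $\operatorname{ct}=\coth$, and lift points to the hyperboloid. Write $X\cdot Y$ for the Euclidean or Lorentz product. Let $t_j$ be the length of the edge $A_jA_{j+1}$, and let $\theta_j\in(0,\pi/2)$ be its angle with the normal at $A_j$.

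The space $V/\langle A_j,A_{j+1}\rangle$ is the normal space of an edge, so it carries a Euclidean metric. The two edges at a vertex induce the same metric on $E_j$. We obtain a $U$-invariant Euclidean metric $g$ on $E$.

If $N_j$ is the unit normal, then
$$\Lambda_jx\cdot y=-2S_j(x,y),\qquad |\xi_j|=\tan\theta_j,\qquad u_j=\frac{\operatorname{ct}t_{j-1}+\operatorname{ct}t_j}{\cos\theta_j},$$
and $g(x,y)=x\cdot y-\cos^2\theta_j\,(\xi_j\cdot x)(\xi_j\cdot y)$. Dividing $\alpha_j$ by $\cos\theta_j$ gives the balanced normalization, with $l_j=\operatorname{sn}t_j$. In that normalization, (2) becomes the usual mirror formula
$$g(H_jx,y)=(\operatorname{ct}t_{j-1}+\operatorname{ct}t_j)\,g(x,y)-2\cos^2\theta_j\,S_j(x,y). \tag{19}$$

To a projective point $O$ we attach a function $Y$ on the ambient space. Along unit-speed geodesics it satisfies the equation in the last column.

| Setting | $Y(X)$ | Equation |
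|---|---|---|
| $\mathbb R^d$, $O$ finite | $\frac12\lVert X-O\rVert^2$ | $Y''=1$ |
| $\mathbb R^d$, $O$ a direction | $X\cdot O$ | $Y''=0$ |
| $\mathbb H^d$, $0\ne O\in V$ | $X\cdot O$ | $Y''=Y$ |

### Spatial orbits

We first show that every spatial orbit is nondegenerate. Suppose $0\ne O\in W\cap\bigcap_j\ker\alpha_j$. The gradient of $Y$ is then tangent to the mirror at every vertex. So $Y$ is a periodic $C^1$ function along the trajectory.

This is impossible if $Y''=1$. If $Y''=0$, then $Y$ is constant, so $O$ is orthogonal to all edges while lying in their span. If $Y''=Y$, then $Y\equiv0$, so $O\in W\cap W^\perp=0$. Each case is a contradiction.

Thus $U|_F$ is a nontrivial rotation and $\operatorname{im}(U-1)=F$.

*Suppose $U|_F\ne-1$.* By Lemma 5, the $S_j$ form an arithmetic progression. It is bounded because $U$ is orthogonal, so it is constant and $U$-invariant. Hence $S_j|_F$ is a multiple of $g|_F$, and $G_j|_F$ is scalar by (19). Its trace is zero, so $G_j|_F=0$. The first identity in (9) now says that $U|_F$ is scalar, a contradiction.

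*Suppose $U|_F=-1$.* By Lemma 4, $S_j=0$, so $G_j=\operatorname{sn}(t_{j-1}+t_j)$. By (9), $G_1=G_3$ and $G_2=G_4$. Hence $t_1=t_3$ and $t_2=t_4$. The first identity in (9) becomes
$$\operatorname{sn}^2(t_1+t_2)=\operatorname{sn}^2t_1+\operatorname{sn}^2t_2 .$$
This is false, since $\operatorname{sn}(t_1+t_2)\ge\operatorname{sn}t_1+\operatorname{sn}t_2$ and both terms are positive.

### Planar orbits

Suppose the planar orbits form a set $Z$ of positive measure. The point $O$ of Lemma 2 is a function of $A_1$ alone, and also a function of $A_2$ alone. By Fubini it is constant on a subset of positive measure. Replace $Z$ by that subset.

If $O$ is a Euclidean direction, then $\lambda_j=0$, so $S_j=0$ and $G_j=t_{j-1}+t_j>0$. This contradicts $G_1=-G_3U$ on $E/F$.

In the other two settings, put $\rho_j=Y(A_j)$, and let $p_j$ be the derivative of $Y$ at $A_j$ along the outgoing edge. Let $P$ be the perimeter of $A_1A_2A_3A_4$. These are $C^1$ functions on $M$.

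On $Z$, the gradient of $Y$ at $A_j$ is nonzero and normal to the mirror. Hence $d\rho_j=0$ and $p_j\ne0$, and the incoming derivative of $Y$ is $-p_j$. Also $dP=0$ on $Z$, because billiard orbits are critical points of the perimeter.

On $Z$, the quantity
$$I=p_j^2-2\rho_j\ \text{ in }\mathbb R^d,\qquad I=p_j^2-\rho_j^2\ \text{ in }\mathbb H^d$$
is independent of $j$. By (D), $2p_j\,dp_j=dI$ for every $j$. With $A_1$ fixed, $p_1$ is a nonzero constant times $\cos\theta_1$. So $dI\ne0$, and therefore $I\ne0$ almost everywhere.

We use one elementary fact. If four real numbers have sum zero and sum of cubes zero, then they split into opposite pairs. Indeed, by Newton's identities they are the roots of an even polynomial.

*In $\mathbb R^d$* we have $t_j=-p_j-p_{j+1}$, so $P=-2\sum p_j$. Then $dP=0$ gives $\sum p_j^{-1}=0$. Applying (D) again gives $\sum p_j^{-3}=0$. So the $p_j$ split into opposite pairs and $P=0$, which is absurd.

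*In $\mathbb H^d$* we have $\rho_{j+1}-p_{j+1}=e^{t_j}(\rho_j+p_j)$. With $r_j=\rho_j/p_j$, this gives
$$P=\sum_j\log\left|\frac{r_j-1}{r_j+1}\right|,\qquad dr_j=-r_j(1-r_j^2)\,\frac{dI}{2I}.$$
Then $dP=0$ gives $\sum r_j=0$. Applying (D) again gives $\sum r_j^3=0$. So the $r_j$ split into opposite pairs, and again $P=0$.

The planar orbits are therefore null as well. This proves Theorem D. ∎
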